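# Pricing against an outside network: inapproximability and the exact price of revenue maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** An intermediary controls some links of a network, and its customers can also use links that it does not control. We settle three open problems about such an intermediary.

1. Stackelberg shortest-path pricing with $k$ toll arcs is NP-hard to approximate within $(\frac12-\varepsilon)\log_2 k$. This matches the 2005 algorithm of Roch, Savard and Marcotte, including the leading constant. The best previous hardness factor was $2-\varepsilon$.
2. The Stackelberg minimum spanning tree game has no constant-factor approximation unless P = NP.
3. The price of revenue maximization of a trading platform is exactly $3.146\ldots$. It was conjectured to be 2, and the best upper bound was logarithmic.

## 1. Problems and results

Chapter 4 of Ma's thesis [1], based on work with D'Amico-Wong, Gonczarowski and Parkes [2], studies a platform whose users can also trade without it. It asks whether the platform can compute near-optimal revenue, and how much welfare is lost when it maximizes revenue. The first question is also a long-standing problem in Stackelberg network pricing. We treat the two classical network models and the platform model.

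### Shortest-path pricing

This problem, **StackSP**, is due to Labbé, Marcotte and Savard [3]. A directed graph has nonnegative base costs, terminals $s,t$, and $k$ toll arcs. Some $s$–$t$ path is toll-free, meaning that it has no toll arc. The leader sets nonnegative tolls. One follower then takes a shortest $s$–$t$ path, with ties broken for the leader, who collects the tolls on that path.

Roch, Savard and Marcotte [4] gave a $(\frac12\log_2k+1)$-approximation. Joret [5] proved APX-hardness. Briest, Chalermsook, Khanna, Laekhanukit and Nanongkai [6] proved hardness within $2-\varepsilon$, which to my knowledge is the best previous bound.

**Theorem 1.** For every fixed $\varepsilon\in(0,\frac12)$, it is NP-hard to approximate StackSP within $(\frac12-\varepsilon)\log_2k$, even on acyclic graphs.

The same hardness holds for undirected graphs, and for a platform that charges a fee per link in a buyer–seller market (§2.4).

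### Spanning-tree pricing

In **StackMST**, an undirected graph has red edges with fixed costs and blue edges that the leader prices. The red edges contain a spanning tree. The follower buys a minimum spanning tree, preferring blue edges in ties. The leader collects the prices of its blue edges.

Cardinal et al. [7] proved APX-hardness and gave a $(1+\ln k)$-approximation for $k$ blue edges. They called the existence of a constant-factor approximation a central open question; see also [8].

**Theorem 2.** It is NP-hard to approximate StackMST within any constant factor. Moreover, there is $c>0$ such that no polynomial-time algorithm achieves ratio $(\log N)^c$ on $N$-vertex graphs, unless NP has quasi-polynomial-time algorithms.

### Trading platforms

In the model of [1, 2], unit-demand buyers $i$ have values $v_{ij}\ge0$ for unit-supply sellers $j$. A set $E_0$ of *world links* is always available, and the platform adds a set $P$ of other links. Write $W(E)$ for the maximum weight of a matching in $E$, and $W^*$ for its value when all links are present.

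The market clears at a maximum-weight matching $\mu$ of $E=E_0\cup P$, with ties broken by the platform. Prices are the maximum competitive prices [9],
$$p_j=W(E)-W(E-j),$$
where $E-j$ deletes seller $j$. The platform's revenue is $\sum_{ij\in\mu\cap P}p_j$, up to a fixed commission rate.

The *price of revenue maximization* (PRM) is the supremum of $W^*/W(E_0\cup P)$ over all markets and all revenue-optimal $P$. For markets with $n$ agents on the smaller side, [1, 2] bound this ratio by $1+\sum_{i\le n}1/i$. They prove $\mathrm{PRM}\ge2$ and conjecture equality. They also show that maximizing revenue is APX-hard.

**Theorem 3.** $\mathrm{PRM}=\rho$, where $\rho=3.14619\ldots$ is the root greater than 1 of $\rho=2+\ln\rho$.

**Theorem 4.** For every fixed $\varepsilon\in(0,1)$, it is NP-hard to approximate the platform's optimal revenue within $N^{1-\varepsilon}$ in markets with $N$ agents, even if all values are 0 or 1.

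The four proofs are independent, and notation is local to each section.

## 2. Shortest paths: proof of Theorem 1

We reduce from 3SAT. Two ingredients come from [4]: shortcuts between contradictory literals, and recursive networks on which the leader can collect little of the savings she offers. We put a copy of the formula at every leaf of such a network. A path then saves nothing unless it spells out a complete truth assignment, and a single violated clause creates a cheap shortcut.

### 2.1 Construction

Let $\varphi$ be a 3-CNF formula with $n$ variables and $m$ clauses, and let $L\ge2$. All toll arcs have base cost 0. We write $c(Q)$ for the base cost of a path $Q$, and $Q[u,v]$ for its subpath from $u$ to $v$.

**Cells.** A *stage* for a set of literals has a first vertex $u$, a last vertex $v$, and one *option* vertex $o$ labelled by each literal. Each option has toll arcs $u\to o\to v$.

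A *cell* is a series of $m$ clause stages, one per clause, followed by $n$ variable stages, one per pair of complementary literals. The first and last vertices of a cell $x$ are $x^-$ and $x^+$.

**Ladders.** The ladder $Z_0$ is one cell. The ladder $Z_\ell$ has a new source $\sigma$, a new sink $\tau$, and two copies $Z',Z''$ of $Z_{\ell-1}$, with sources $\sigma',\sigma''$ and sinks $\tau',\tau''$. It has five further toll-free arcs:

- $\sigma\to\sigma'$, $\ \tau'\to\sigma''$ and $\tau''\to\tau$, of cost 0;
- $\sigma\to\sigma''$ and $\tau'\to\tau$, of cost 1.

Index the cells of $Z_\ell$ by $\{0,1\}^\ell$, with first bit 0 in $Z'$ and 1 in $Z''$. Let $a(x)$ and $b(x)$ be the numbers of ones and zeros in the index of $x$.

**Lemma 5.** The following hold in $Z_\ell$.

(a) Every source–sink path visits a cell. There is a unique toll-free path from $\sigma$ to $x^-$, of cost $a(x)$, and a unique toll-free path from $x^+$ to $\tau$, of cost $b(x)$. Hence a source–sink path that visits exactly one cell costs $\ell$.

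(b) If a source–sink path $Q$ visits at least two cells, then it visits consecutive cells $x,y$ with
$$c(Q[\sigma,y^-])\ge a(y)-1,\qquad c(Q[x^+,\tau])\ge b(x)-1 .$$

*Proof.* Part (a) is immediate by induction on $\ell$.

For (b), suppose first that $Q$ meets only one of $Z',Z''$, and apply induction in that copy. The arcs joining the copy to $\sigma$ and $\tau$ add equal amounts to the two sides of each inequality.

Otherwise let $x$ be the last cell of $Q$ in $Z'$, and $y$ its first cell in $Z''$. Then $Q$ contains the toll-free path from $\sigma''$ to $y^-$, of cost $a(y)-1$. It also contains the toll-free path from $x^+$ to $\tau'$, of cost $b(x)-1$. ∎

**The network.** Take $L$ copies of $Z_L$, with sources $\sigma_i$ and sinks $\tau_i$, and new vertices $s,t$. Add toll arcs $\tau_i\to\sigma_{i+1}$ for $i<L$, called *gates*. Add the following toll-free arcs.

- An arc $s\to t$ of cost $L^2$.
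- For each $i$, an arc $s\to\sigma_i$ of cost $(i-1)L$ and an arc $\tau_i\to t$ of cost $(L-i)L$.
- *Conflict arcs.* Let $x$ be a cell of ladder $i$ and $y$ a cell of ladder $j>i$. Join each variable option of $x$ to each clause option of $y$ with the complementary label, at cost
$$b(x)+(j-i-1)L+a(y).$$

The network is acyclic, and all base costs are integers in $[0,L^2]$.

### 2.2 Satisfiable formulas give revenue at least $L(L-1)$

Fix a satisfying assignment. Put toll $L$ on each gate, and toll 0 on both toll arcs of each true option. *Close* both toll arcs of each false option by giving them toll $L^2+1$.

One end of every conflict arc is false. A variable option has only one incoming arc, and a clause option has only one outgoing arc. So every $s$–$t$ path through a conflict arc uses a closed arc.

Any other path, except the arc $s\to t$, enters at some $\sigma_i$, crosses $j-i$ gates, and leaves at some $\tau_j$. Its length is at least
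$$(i-1)L+(j-i)L+(L-j)L=L(L-1).$$
A path that visits every cell along true options has base cost 0 and tolls $L(L-1)$. It is therefore a shortest path.

### 2.3 Unsatisfiable formulas give revenue at most $2L$

Fix any tolls and any shortest path $P$. Suppose $u$ precedes $v$ on $P$ and some toll-free $u$–$v$ path costs $D$. Since $P[u,v]$ is a shortest path,
$$\text{total toll on }P[u,v]\ \le\ D-c(P[u,v]).\tag{1}$$

Charge the base cost of $P$ to the ladders as follows.

- An arc inside a ladder is charged to that ladder.
- Every other arc charges $L$ to each ladder that it skips entirely.
- A conflict arc from cell $x$ to cell $y$ also charges $b(x)$ to the ladder of $x$ and $a(y)$ to the ladder of $y$.

This accounts exactly for the base cost of every arc.

If $P$ meets ladder $i$, its part there is a single subpath. Extend this subpath to a source–sink path $Q_i$ of the ladder that visits the same cells. By Lemma 5(a), ladder $i$ is charged exactly $c(Q_i)$.

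Call a ladder *rich* if $P$ visits at least two of its cells. Every other ladder is charged exactly $L$. If no ladder is rich, then $c(P)=L^2$, and (1) applied to the arc $s\to t$ shows that the revenue is 0.

Otherwise let $i_1<\dots<i_r$ be the rich ladders. Let $x_h,y_h$ be the cells that Lemma 5(b) gives for $Q_{i_h}$. The path $P$ contains $x_h^+$ and then $y_h^-$. Conflict arcs enter cells only at clause options, so $P$ traverses **all variable stages of $x_h$**. They leave cells only at variable options, so $P$ traverses **all clause stages of $y_h$**.

Let $h<r$. The variable options of $P$ in $x_h$ form a truth assignment, which violates some clause. The option that $P$ uses for this clause in $y_{h+1}$ is false under that assignment. So a conflict arc joins a vertex $u_h$ of $P$ in $x_h$ to a vertex $v_{h+1}$ of $P$ in $y_{h+1}$. The ladders between them are not rich, so Lemma 5(b) gives
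$$c(P[u_h,v_{h+1}])\ge (b(x_h)-1)+(i_{h+1}-i_h-1)L+(a(y_{h+1})-1).$$
The right side is the cost of the conflict arc minus 2. By (1), the toll on $P[u_h,v_{h+1}]$ is at most 2.

There is a toll-free path from $s$ to $y_1^-$ of cost $(i_1-1)L+a(y_1)$, while
$$c(P[s,y_1^-])\ge(i_1-1)L+a(y_1)-1.$$
So the toll on $P[s,y_1^-]$ is at most 1. Symmetrically, the toll on $P[x_r^+,t]$ is at most 1.

Since $x_h$ precedes $y_h$, these $r+1$ subpaths cover $P$. Tolls are nonnegative, so the revenue is at most $1+2(r-1)+1\le2L$.

### 2.4 Parameters and variants

Let $S=6m+4n+1$, so that $k\le L\,2^LS$. Choose $L=\lceil\varepsilon^{-1}\log_2S\rceil$. The network has polynomial size, and
$$\log_2k\le(1+\varepsilon)L+\log_2L .$$
The gap between the two cases is $(L-1)/2$. For large $S$ this exceeds $(\frac12-\varepsilon)\log_2k$, which proves Theorem 1. ∎

**Undirected graphs.** Let $K=L^2+1$, and let $\iota$ be a topological numbering. Add $K(\iota(v)-\iota(u))$ to the base cost of each arc $u\to v$, and forget directions. All formerly directed $s$–$t$ paths gain the same amount. Every other $s$–$t$ path gains at least $2K$ more, so it is longer than the edge $st$. Revenues are unchanged.

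**Platforms that charge link fees.** Suppose a platform sets a nonnegative fee on each non-world link, and the market selects a matching of maximum value net of fees. The platform collects the fees on that matching.

Create a buyer $B_u$ for each vertex $u\ne t$ and a seller $S_u$ for each $u\ne s$. For $u\neq s,t$, let $B_uS_u$ be a world link of value $K$. Each arc $u\to v$ becomes a link $B_uS_v$ of value $K-c(u\to v)$, which is a world link exactly when the arc is toll-free. All other pairs have value 0 and can be ignored.

By acyclicity, perfect matchings correspond to $s$–$t$ paths. With $N$ buyers, their net value is $NK$ minus the length of the path. Every other matching has net value at most $(N-1)K<NK-L^2$, so it is never selected. Revenues are again unchanged.

## 3. Spanning trees: proof of Theorem 2

We reduce from set packing. Let $\mathcal H$ be a nonempty family of $g$-element subsets of $[n]$, with $g\ge2$. Let $\nu$ be the largest number of pairwise disjoint sets in $\mathcal H$.

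**Proposition 6.** For every $L\ge2$, one can construct in time $(n+|\mathcal H|)^{O(L^3)}$ a StackMST instance with
$$\frac{L\nu}{2n}\ \le\ \mathrm{OPT}\ \le\ \frac{3L\nu}{n}+2g+2 .$$

The red edges will form a tree with $L$ levels. Cheap blue edges sold deep in the tree merge higher vertices into clusters, and revenue at each level is governed by the number of clusters. We arrange that a small cluster either contains a set of $\mathcal H$ or gives up an entire branch below it. The losses of branches telescope over the levels.

### 3.1 Construction

Let $\Lambda=\mathcal H\sqcup[g]$ be the set of *labels*. Let $C$ be the set of words over $\Lambda$ of length between 1 and $L$.

Lazebnik and Ustimenko [10] explicitly construct, for every prime power $q$ and odd $r\ge3$, a $q$-regular bipartite graph with $q^r$ vertices on each side and girth at least $r+5$. Choose a prime $q\in[|C|,2|C|]$ and an odd $r\in\{L+1,L+2\}$. Call the graph $G_0$, and put $M=q^r$. Thus $4\le M\le|\Lambda|^{O(L^2)}$.

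Decompose $G_0$ into $q$ perfect matchings. Assign a different one to each word $w\in C$, and regard it as a permutation $\pi_w$ of $[M]$.

**Port graphs.** We define bipartite graphs $\Gamma_0,\dots,\Gamma_L$. The vertices of $\Gamma_d$ are the *ports of depth $d$*, and its edges are properly coloured by words of length $d$. The graph $\Gamma_0$ is a single edge between a left port and a right port.

Given $\Gamma_{d-1}$, define the following objects of depth $d$. Each inherits its side, left or right, from $p$.

- A *fibre* is a pair $u=(p,z)$, where $p$ is a port of depth $d-1$ and $z\in[M]$.
- A *hub* is a pair $(u,a)$ with $a\in[n]$. It is a *child* of $p$.
- A *port* is a triple $(u,a,j)$ with $j\in[g]$. It is *owned* by the hub $(u,a)$.

First form a graph $\Delta_d$ on the fibres. Let $pp'$ be an edge of $\Gamma_{d-1}$ of colour $w$, with $p$ on the left. For each $\lambda\in\Lambda$ and $z\in[M]$, join $(p,z)$ to $(p',\pi_{w\lambda}(z))$ by an edge with label $\lambda$ and colour $w\lambda$.

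This colouring is proper. So a cycle in $\Delta_d$ projects to a closed walk in $G_0$ whose consecutive edges are distinct. Therefore
$$\Delta_d\text{ has no parallel edges and no cycle of length at most }L.\tag{2}$$

Each edge $uu'$ of $\Delta_d$ now *produces* edges of $\Gamma_d$, according to its label.

- A label $e=\{e_1<\dots<e_g\}\in\mathcal H$ joins $(u,e_i,j)$ to $(u',e_j,i)$ for all $i,j\in[g]$.
- A label $j\in[g]$ joins $(u,a,j)$ to $(u',a,j)$ for all $a\in[n]$.

Both rules are symmetric in $u,u'$ and produce a matching. The new edges inherit the colour of $uu'$, so $\Gamma_d$ is properly coloured. Their *parent* is the edge $pp'$ from which $uu'$ arose.

**The instance.** The vertices are the hubs of depths $1,\dots,L$, together with a root that owns both ports of depth 0. On each side there are $(gMn)^d$ ports of depth $d$, and
$$N_d=Mn(gMn)^{d-1}$$
hubs of depth $d$.

- For each port $p$ of depth $d-1$, join each child of $p$ to the owner of $p$ by a **red** edge of cost $1/N_d$. These edges form a spanning tree.
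- For each edge $pp'$ of $\Gamma_{d-1}$, join each child of $p$ to each child of $p'$ by a **blue** edge *of depth $d$*.

Such a blue edge *lies over* $pp'$ and over all ancestors of $pp'$. If a blue edge lies over an edge between two ports, then its ends lie in the red subtrees of children of those two ports.

### 3.2 Lower bound on OPT

Fix a packing $\mathcal P$ of $\nu$ sets. We construct perfect matchings $\mu_d$ of $\Gamma_d$, starting with $\mu_0=\Gamma_0$.

Let $pp'\in\mu_{d-1}$ have colour $w$, with $p$ on the left. Match the port $(p,z,a,j)$ to
$$\begin{cases}(p',\pi_{we}(z),e_j,i)&\text{if }a=e_i\text{ for some }e\in\mathcal P,\\ (p',\pi_{wj}(z),a,j)&\text{if }\mathcal P\text{ does not cover }a.\end{cases}$$
This rule is an involution on the pairs $(a,j)$, and for each such pair it permutes $z$. So $\mu_d$ is a perfect matching, and its edges have parents in $\mu_{d-1}$.

Give price $1/N_d$ to each blue edge of depth $d$ that lies over an edge of $\mu_{d-1}$. Price all other blue edges above every red cost. Run Kruskal's algorithm.

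Fix $pp'\in\mu_{d-1}$, and let $U$ be the union of the red subtrees of the children of $p$ and $p'$. For $z\in[M]$ and $e\in\mathcal P$, let $U_{z,e}\subseteq U$ be the union of the red subtrees of the $2g$ hubs
$$(p,z,a),\quad(p',\pi_{we}(z),a)\qquad(a\in e).$$
These $M\nu$ sets are disjoint, and $\mu_d$ matches the ports of these $2g$ hubs among themselves.

An edge lighter than $1/N_d$ either stays inside the red subtree of a hub of depth $d$, or lies over an edge of $\mu_d$. So no such edge leaves $U$ or any $U_{z,e}$. Just before weight $1/N_d$ is processed, $U$ therefore consists of at least $M\nu$ components. The blue edges of that weight merge them into one, so at least $M\nu-1\ge M\nu/2$ of these edges are bought.

There are $N_d/(Mn)$ choices of $pp'$, and their sets $U$ are disjoint. Each depth therefore earns at least $\nu/(2n)$.

### 3.3 Upper bound on OPT

Fix any prices and any minimum spanning tree. Every purchased edge has weight at most $1/N_1$. A purchased blue edge of positive price has *class* $d$ if its price lies in $(1/N_{d+1},1/N_d]$, where we set $1/N_{L+1}=0$.

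The edges of class $d$ and depth less than $d$ form a forest on the hubs of depth less than $d$. Their number is at most $2\sum_{j<d}N_j\le N_d/n$. Over all $d$, these edges earn at most $L/n\le L\nu/n$.

Let $F_d$ be the set of edges of class $d$ and depth at least $d$. It remains to bound $\sum_d|F_d|/N_d$.

For $0\le d\le L$, call an edge of $\Gamma_d$ *live* if some edge of $F_{d+1}\cup\dots\cup F_L$ lies over it. The parent of a live edge is live. A port is *live* if it meets a live edge, and *dead* otherwise. Put
$$\phi_d=\frac{\text{number of live ports of depth }d}{(gMn)^d}\in[0,2].$$

Fix $d\ge1$. Call a hub of depth $d$ *active* if it is a child of a live port. There are $\phi_{d-1}N_d$ active hubs, and they own every live port of depth $d$. Let $K_d$ be the graph on the active hubs in which each live edge of $\Gamma_d$ joins the owners of its two ports.

**Claim.** $|F_d|$ is at most the number of components of $K_d$.

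Contract all edges of weight at most $1/N_{d+1}$. By Kruskal's algorithm, $F_d$ remains a forest. Each component of $K_d$, together with the red subtrees of its hubs, is contracted into a single vertex. Each edge of $F_d$ lies over a live edge of $\Gamma_{d-1}$, so both its ends lie in subtrees of active hubs. The claim follows.

We count three kinds of components of $K_d$.

*(i) Components with a dead port.* Active hubs own exactly $gN_d(\phi_{d-1}-\phi_d)$ dead ports, so there are at most that many such components.

*(ii) Components with more than $L$ hubs.* There are at most $2N_d/L$ of these.

*(iii) All other components.* Let $X$ be one, and consider the edges of $\Delta_d$ that produce its live edges. They form a nonempty graph on at most $L$ fibres. By (2), this graph is a forest. Let $u$ be a leaf and $uu'$ its unique edge.

Take a hub $(u,a)$ of $X$. Each of its $g\ge2$ ports meets a live edge, and all these edges must be produced by $uu'$. An edge with a label in $[g]$ reaches only one port of each hub. So the label of $uu'$ is a set $e\in\mathcal H$ containing $a$. Consequently $X$ contains all the hubs
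$$(u',e_1),\dots,(u',e_g).$$

Assign $X$ to the fibre $u'$. Different components assigned to one fibre give disjoint sets of $\mathcal H$, so each fibre receives at most $\nu$ components. There are $2N_d/n$ fibres, so there are at most $2N_d\nu/n$ components of kind (iii).

Adding the three counts gives
$$\frac{|F_d|}{N_d}\le g(\phi_{d-1}-\phi_d)+\frac2L+\frac{2\nu}{n}.$$
The sum over $d$ is at most $2g+2+2L\nu/n$. Together with the $L\nu/n$ set aside above, this gives the upper bound. The instance has $O(N_L)=(n+|\mathcal H|)^{O(L^3)}$ vertices, which completes the proof of Proposition 6. ∎

### 3.4 The gap

We use the standard consequence of the PCP theorem and parallel repetition, applied to bounded-occurrence 3SAT [11, 12, 13].

> For every integer $t\ge1$, a 3-CNF formula of size $s$ can be converted in time $s^{O(t)}$ into a system of $m$ constraints on pairs of variables. The alphabet size and the number of constraints on each variable are $2^{O(t)}$. If the formula is satisfiable, all constraints can be satisfied. Otherwise at most $2^{-t}m$ can be satisfied simultaneously.

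Following [14], form a graph with one vertex for each constraint and each assignment to its two variables that satisfies it. Join two vertices if they disagree on a variable. The graph has $2^{O(t)}m$ vertices and maximum degree $D=2^{O(t)}$. Its independence number is the maximum number of simultaneously satisfiable constraints.

Represent each vertex by its set of incident edges, padded with new elements to size $g=D+2$. This is a set-packing instance with $n\le Am$ for an integer $A=2^{O(t)}$. We have $\nu=m$ in the satisfiable case, and $\nu\le2^{-t}m$ otherwise.

Apply Proposition 6 with $L=2^t(2g+2)A=2^{O(t)}$. Then $2g+2\le2^{-t}Lm/n$, and the two cases give respectively
$$\mathrm{OPT}\ge\frac{Lm}{2n}\qquad\text{and}\qquad\mathrm{OPT}\le4\cdot2^{-t}\,\frac{Lm}{n}.$$
The gap is $2^t/8$, and the reduction takes time $s^{2^{O(t)}}$.

Constant $t$ proves the first part of Theorem 2. For $t=\lceil\log_2\log_2s\rceil$, the gap is at least $(\log_2s)/8$, and the instance size and running time are $2^{(\log s)^{O(1)}}$. This proves the second part. ∎

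## 4. The price of revenue maximization: proof of Theorem 3

Two bounds follow directly from the price formula. If $ij\in\mu$, then $p_j\le v_{ij}$, so revenue never exceeds welfare. If buyer $i$ also has an available link to an unsold seller $j'$, then
$$p_j\le v_{ij}-v_{ij'}.\tag{3}$$

### 4.1 Upper bound

Let $f(P)=W(E_0\cup P)$, and let $R^*$ be the optimal revenue. We start from an observation used in [2]. If $e=ij\in P$ and $f(P)>f(P\setminus e)$, then $e$ belongs to every optimal matching, and $p_j\ge f(P)-f(P\setminus e)$. Hence, for every $P$,
$$\sum_{e\in P}\bigl(f(P)-f(P\setminus e)\bigr)\le R^*.$$

Let $Q$ be the set of non-world links in a matching of weight $W^*$. Let $Q_q$ contain each link of $Q$ independently with probability $q$, and put $F(q)=\mathbb E f(Q_q)$. Differentiating gives
$$qF'(q)=\mathbb E\sum_{e\in Q_q}\bigl(f(Q_q)-f(Q_q\setminus e)\bigr)\le R^*.$$
Splitting a matching into world links and added links gives $F(q)\le W(E_0)+qW^*$. Also $F(1)=W^*$. Integrating from $q$ to 1 yields
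$$W^*\le W(E_0)+qW^*+R^*\ln(1/q)\qquad(0<q\le1).\tag{4}$$

Let $w$ be the welfare under any revenue-optimal choice. Then $w\ge W(E_0)$ and $w\ge R^*$. If $w=0$, then (4) forces $W^*=0$. Otherwise put $x=W^*/w$ and $q=1/x$. Then (4) gives $x\le2+\ln x$, so $x\le\rho$.

The same constant arises in Fei's analysis of bilateral trade [15].

### 4.2 Lower bound

We build a chain of markets at rapidly decreasing price scales. In each, the platform can collect essentially all of the existing welfare while creating essentially none. Creating real value in one market destroys this opportunity in all later ones.

Fix $0<\theta<1/\rho$, and put
$$h(y)=\max\{0,1-\theta/y\},\qquad \beta=\int_0^1h(y)\,dy=1-\theta+\theta\ln\theta .$$
The function $\beta-\theta$ is strictly decreasing in $\theta$ and vanishes at $1/\rho$. So $\beta>\theta$, and $\beta\to1/\rho$ as $\theta\to1/\rho$.

**The market.** There are $T$ blocks, of sizes $n_1=\lceil1/\theta\rceil$ and $n_{t+1}=2n_t^3$. Note that $\sum_t1/n_t\le1$.

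Consider block $t$, and write $n=n_t$. It has buyers $1,\dots,n$ and *ordinary* sellers $1,\dots,n$. For $t\ge2$, seller 1 of block $t-1$ also serves as seller $n+1$ of block $t$. Buyer $i$ values seller $j$ at
$$v_{ij}=\frac1n\left(h(j/n)+\frac{j}{n^2}-\frac{(i-j)^2}{2n^4}\right).$$
The pair $ij$ is a world link exactly when $i\ne j$. Each buyer also has a *private* seller, which she values at $1/n$ and to which she has no world link. All other values are 0. Matching every buyer to her private seller shows $W^*\ge T$.

Since $|i-j|\le n$, the following properties hold.

- **(V1)** $v_{ij}$ is strictly increasing in $j$, and $h(j/n)/n<v_{ij}\le2/n$.
- **(V2)** $v_{ij}+v_{i'j'}>v_{ij'}+v_{i'j}$ whenever $i<i'$ and $j<j'$.
- **(V3)** No buyer values ordinary seller $j$ of a block more than buyer $j$ of that block does. For $j=1$ this uses $v_{11}\ge1/n_t^3=2/n_{t+1}$.

Let $D_t=\sum_{j\le n_t}v_{jj}$. Comparing with the integral gives $\beta\le D_t\le\beta+2/n_t$.

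Suppose the platform adds exactly the diagonal links $jj$. By (V3), they form an optimal matching with prices $p_j=v_{jj}$. Hence $R^*\ge T\beta$.

Now fix any revenue-optimal choice, with matching $\mu$, and discard pairs of value 0 from $\mu$. Let $k_t$ be the number of buyers of block $t$ who use their private sellers. Let $t_0$ be the first block with $k_{t_0}\ge2$, or $T+1$ if there is none.

**Lemma 7.** For $t\ge t_0$, no buyer of block $t$ is matched to that block's seller 1. For $t>t_0$, the buyers of block $t$ generate revenue at most $\theta$.

*Proof.* Suppose a buyer of block $t_0$ holds seller 1. Since $k_{t_0}\ge2$, at least two of the sellers $2,\dots,n$ are unsold. The buyer has a world link to at least one of them. By (V1), switching would increase welfare, which is a contradiction.

Now let $t>t_0$, and write $k=k_t$. By induction, no buyer outside block $t$ holds any of its sellers $2,\dots,n+1$.

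Consider all matchings of the block's other $n-k$ buyers into sellers $1,\dots,n+1$, ignoring which links are available. By (V1) and (V2), the unique best one assigns these buyers, in increasing order, to sellers $k+2,\dots,n+1$. Every buyer then receives a seller with a strictly larger index. So this matching uses only world links, and it is compatible with the rest of $\mu$. By optimality, $\mu$ agrees with it.

Thus the block uses neither seller 1 nor any diagonal link, and sellers $2,\dots,k+1$ are unsold. All its revenue comes from private sellers.

If $k\le1$, this revenue is at most $1/n\le\theta$. If $k\ge2$, every buyer has a world link to one of the unsold sellers $k$ and $k+1$. By (3) and (V1), each of the $k$ private prices is at most $(1-h(k/n))/n\le\theta/k$. ∎

The buyers of a block $t<t_0$ obtain total value at most
$$D_t+\frac2{n_t}+\frac1{n_t}\le\beta+\frac5{n_t},$$
counting the block's own sellers, seller $n_t+1$, and at most one private seller. The buyers of any block obtain total value at most 2.

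Put $r=T+1-t_0$. By Lemma 7,
$$T\beta\le R^*\le(T-r)\beta+5+2+r\theta .$$
Hence $r\le7/(\beta-\theta)$, a bound independent of $T$. The welfare of $\mu$ is therefore at most
$$T\beta+5+\frac{14}{\beta-\theta}.$$
Letting $T\to\infty$ gives $\mathrm{PRM}\ge1/\beta$. Letting $\theta\to1/\rho$ completes the proof. ∎

This lower bound holds for every revenue-optimal choice, so it does not depend on unfavourable tie-breaking.

## 5. Hardness for the platform: proof of Theorem 4

Take a 3-CNF formula with $n$ variables and $m$ clauses, and an integer $K\ge2$. Create a seller $w_\lambda$ for each literal $\lambda$ and a seller $y_C$ for each clause $C$. Add the agents below. The listed pairs have value 1, and all others have value 0. A *potential* link is a listed pair that is not a world link.

- Each variable has a buyer with potential links to its two literal sellers.
- Each occurrence of a literal $\lambda$ in a clause $C$ has a buyer $o$ and a seller $o'$. Buyer $o$ has world links to $o'$ and $w_\lambda$, and a potential link to $y_C$.
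- Each clause $C$ has a buyer $f_C$ with potential links to the sellers $o'$ of its occurrences.
- There are *ring* buyers $c_i$ and sellers $z_i$ for $i\in\mathbb Z_K$. Buyer $c_i$ has world links to $z_i$ and to every $y_C$, and a potential link to $z_{i+1}$.

We ignore pairs of value 0. All prices are 0 or 1. Call a seller *tight* if its price is 1. By competitive equilibrium, tight sellers are sold, and every seller linked to the buyer of a tight seller is also tight.

**Satisfiable case.** Add all links $c_iz_{i+1}$, and link each variable buyer to its true literal. In each clause $C$, choose a true occurrence $o$ and add the links $o\,y_C$ and $f_C\,o'$.

The added links form a matching. It extends to a matching of all buyers by giving each remaining occurrence buyer her own seller $o'$. The buyers on added links have no neighbours other than the equally many sellers on added links. So deleting any one of these sellers lowers welfare by 1. The revenue is at least $K$.

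**Unsatisfiable case.** Suppose some link $c_iz_{i+1}$ earns revenue. Then $z_i$ is tight, so it is sold to $c_{i-1}$. Continuing around the ring, every ring buyer holds a tight ring seller.

Every $y_C$ is therefore tight, and is sold to an occurrence buyer $o_C$ of $C$. Then $o_C'$ is tight, and must be sold to $f_C$. No other occurrence buyer $o$ of $C$ can hold a tight literal seller, since $o'$ would then be tight with no buyer left for it.

The literal seller linked to each $o_C$ is tight, so it must be sold to its variable buyer. Each variable buyer holds at most one seller, so the literals of the $o_C$ are consistent. They satisfy every clause, which is a contradiction. Hence ring links earn nothing, and the revenue is at most $n+4m$.

Take $K=(n+4m)^{\lceil2/\varepsilon\rceil}$. The market has $N=O(K)$ agents, and the gap is at least $K^{1-\varepsilon/2}$. This exceeds $N^{1-\varepsilon}$ for large formulas. ∎

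## 6. What remains open

Theorems 1 and 3 are sharp. Theorem 2 rules out constant-factor approximation for StackMST, but leaves a gap between $(\log N)^c$ and the $O(\log N)$ algorithm of [7].
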